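\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{auxthm}[proposition]{Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\gfr}{\mathfrak{g}}
\newcommand{\kfr}{\mathfrak{k}}
\newcommand{\pfr}{\mathfrak{p}}
\newcommand{\afr}{\mathfrak{a}}
\newcommand{\bfr}{\mathfrak{b}}
\newcommand{\zfr}{\mathfrak{z}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Min}{\mathcal{M}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}

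\begin{document}

\title[The image of the comparison map]{The image of the comparison map in bounded cohomology for cocompact lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which real cohomology classes of a cocompact lattice in $SO_0(p,q)$, $q\ge3$, are bounded, in all degrees less than $p$. A complement to the bounded classes is spanned by the products of non-invariant classes of degree $q$ with Pontryagin classes. We also prove boundedness for all classes of lattices in $Sp(p,q)$ in a stable range, for most Hodge types on compact Hermitian locally symmetric spaces of orthogonal type and, in a stable range, of unitary type, and for special cycles of codimension at least twice the rank. The proofs combine a pointwise criterion for boundedness, obtained from invariant theory, with the Vogan--Zuckerman classification and a computation on hyperboloids.
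\end{abstract}

\maketitle

\section{Introduction}

Let $X=G/K$ be a symmetric space of non-compact type, where $G$ is connected and semisimple, with finite center and no compact factor. Let $\Gamma<G$ be a torsion-free cocompact lattice and put $M=\Gamma\backslash X$. A class in $H^k(M;\R)=H^k(\Gamma;\R)$ is \emph{bounded} if it lies in the image $B^k(M)$ of the \emph{comparison map} $H^k_b(\Gamma;\R)\to H^k(\Gamma;\R)$. A complex class is bounded if its real and imaginary parts are. By duality, knowing $B^k(M)$ amounts to knowing which homology classes of $M$ have Gromov norm zero.

Our main result concerns $G=SO_0(p,q)$. Write $H^q_\perp(M)$ for the space of real harmonic $q$-forms orthogonal to the $G$-invariant forms, and let
\[
\Pol=\R[\mathsf p_1,\dots,\mathsf p_{\lfloor (q-1)/2\rfloor}],\qquad \deg\mathsf p_i=4i .
\]
This ring acts on $H^\bullet(M;\R)$ through the Pontryagin classes of the tautological bundle of rank $q$.

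\begin{theorem}\label{ThmOrth}
Let $G=SO_0(p,q)$ with $p\ge q\ge2$. Assume that $k<p$ if $q\ge3$, and that $k<p/2$ if $q=2$. Then the cup product embeds $H^q_\perp(M)\otimes\Pol^{k-q}$ into $H^k(M;\R)$, and
\[
H^k(M;\R)=B^k(M)\oplus\bigl(H^q_\perp(M)\otimes\Pol^{k-q}\bigr).
\]
\end{theorem}

For $p>q\ge 3$ the space $H^q_\perp(M)$ is non-zero for suitable congruence lattices \cite{Li}. For these lattices, and in degrees less than $p$, the comparison map therefore fails to be onto exactly in the degrees $q,q+4,q+8,\dots$ For other classical groups we obtain the following.

\begin{theorem}\label{ThmOther}
Let $p\ge q\ge2$ and $n\ge3$.
\begin{enumerate}
\item[(i)] If $G=Sp(p,q)$, then every class of degree less than $2p$ is bounded.
\item[(ii)] If $G=SU(p,q)$, then every class of Hodge type $(s,t)$ with $s+t<p$ and $|s-t|\notin\{q,2q,\dots,q^2\}$ is bounded.
\item[(iii)] If $G=SO_0(n,2)$, then every class of Hodge type $(s,t)$ with $s,t\ge2$ and $(s,t)\ne(n/2,n/2)$ is bounded.
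\end{enumerate}
\end{theorem}

All our boundedness statements come from a criterion that is valid for every $G$. Let $\gfr=\kfr\oplus\pfr$ be the Cartan decomposition, and for $H\in\pfr$ put $\zfr(H)=\{Y\in\pfr:[H,Y]=0\}$. We call an alternating form $\varphi$ on $\pfr$ \emph{thin} if
\[
\varphi(H,Y_2,\dots,Y_k)=0\qquad\text{for all }H\in\pfr\text{ and }Y_2,\dots,Y_k\in\zfr(H).
\]
The condition is $K$-invariant, so it can be imposed pointwise on differential forms.

\begin{theorem}\label{ThmThin}
For every $G$ and $\Gamma$, each closed thin form on $M$ represents a bounded class.
\end{theorem}

Let us place these results among earlier work. In rank one, all classes of degree at least two are bounded \cite{Gromov,IY}. For simple $G$ of rank $r\ge2$, three things were known.
\begin{itemize}
\item[(a)] Classes of invariant forms are bounded. This was asked by Dupont \cite{Dupont}, proved for Hermitian groups by Hartnick and Ott \cite{HO}, and proved in general by Kupers, Rudenko and Sierra \cite{KRS1}. The latter also showed that the comparison map of $G$ need not be injective \cite{KRS2}.
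\item[(b)] In degrees less than $2r$, no other class is bounded. This is due to Burger and Monod in degree two \cite{BuMo} and to Monod in general \cite{Monod10}.
\item[(c)] Apart from a few spaces of small dimension, all classes of degree at least $\operatorname{srk}X+2$ are bounded, where $\operatorname{srk}X=\max_{H\ne0}\dim\zfr(H)$ is the splitting rank. This is due to Lafont and Wang \cite{LW,Wang1}. Wang found an unbounded class of degree $\operatorname{srk}X$ for a lattice in $SL_n(\R)$ \cite{Wang2}.
\end{itemize}
For $SO_0(p,q)$ we have $2r=2q$ and $\operatorname{srk}X>(p-1)(q-1)$, so that (b) and (c) leave most degrees open when $q\ge 3$ and $p$ is large. To our knowledge, Theorem~\ref{ThmOrth} is the first description of the bounded classes in this intermediate range in the presence of non-invariant cohomology. Its part in degrees less than $2q$ also follows from (a) and (b). It shows that non-invariant bounded classes can appear as soon as (b) allows, while unbounded ones persist far beyond that degree. Theorem~\ref{ThmThin} also yields (a) and (c); we do not claim these as new.

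We do not determine $B^k(M)$ in all degrees, and Theorem~\ref{ThmOther} makes no assertion about the Hodge types that it excludes.

The next section reduces Theorem~\ref{ThmOrth} to two propositions and gives the plan of the article.

\section{Outline of the proof}\label{SecOutline}

Let $G$ and $k$ be as in Theorem~\ref{ThmOrth}. Fix a basis $(P_i)$ of $\Pol^{k-q}$, and represent its elements by invariant forms. The first step sorts the harmonic forms according to thinness.

\begin{proposition}\label{PropSplit}
Every real harmonic $k$-form on $M$ can be written as $\omega'+\sum_i\alpha_i\wedge P_i$, where $\omega'$ is harmonic and thin and $\alpha_i\in H^q_\perp(M)$.
\end{proposition}

The second step shows that the remaining forms are really obstructed.

\begin{proposition}\label{PropUnbounded}
If $\alpha_i\in H^q_\perp(M)$ and the class of $\sum_i\alpha_i\wedge P_i$ is bounded, then all $\alpha_i$ vanish.
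\end{proposition}

By Proposition~\ref{PropSplit} and Theorem~\ref{ThmThin}, the natural map
\[
B^k(M)\oplus\bigl(H^q_\perp(M)\otimes\Pol^{k-q}\bigr)\longrightarrow H^k(M;\R)
\]
is onto, and by Proposition~\ref{PropUnbounded} it is injective. This proves Theorem~\ref{ThmOrth}.

Return now to an arbitrary $G$. Let $\I\subset\Lambda^\bullet\pfr_\C^*$ be the space of thin forms. It contains the ideal $\J$ of forms whose restriction to $\zfr(H)$ vanishes for every $H\ne0$. Both are $K$-invariant and stable under complex conjugation. All forms of degree greater than $\operatorname{srk}X$ lie in $\J$, which accounts for (c). The next lemma accounts for (a).

\begin{lemma}\label{LemInvariant}
Every $K$-invariant form on $\pfr$ is thin.
\end{lemma}

\begin{proof}
Such a form defines an invariant, hence closed, form $\omega$ on the compact dual $G_u/K$, where $\gfr_u=\kfr\oplus i\pfr$. For $\xi,\eta\in\gfr_u$, viewed as Killing fields, Cartan's formulas give $\iota_{[\xi,\eta]}\omega=\pm d\,\iota_\xi\iota_\eta\omega$. As $\gfr_u$ is perfect, $\iota_{iH}\omega$ is exact for every $H\in\pfr$. Let $L_u$ be the identity component of the centralizer of $iH$ in $G_u$. Its orbit through the base point is a compact symmetric space with tangent space $i\zfr(H)$. On this orbit $\iota_{iH}\omega$ is exact and $L_u$-invariant. By averaging it has an invariant primitive. Invariant forms on a symmetric space are closed, so $\iota_{iH}\omega$ vanishes on the orbit.
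\end{proof}

In Section~\ref{SecMinimal} we construct straight simplices in $X$ from minimal vectors in a representation of $G$. Section~\ref{SecIntegrals} bounds the integrals of thin forms over them and proves Theorem~\ref{ThmThin}. Proposition~\ref{PropSplit} and Theorem~\ref{ThmOther} are proved in Section~\ref{SecHarmonic}, and Proposition~\ref{PropUnbounded} in Section~\ref{SecUnbounded}.

\section{The role of minimal vectors}\label{SecMinimal}

Linear simplices in the cone of positive definite matrices were used by Savage \cite{Savage} and Bucher-Karlsson \cite{Bucher}, and simplices defined by minimizing a convex function by Lafont and Schmidt \cite{LS}. We combine the two ideas. The function is chosen so that the derivatives of all simplices are parametrized continuously by one compact semialgebraic set.

In this section and the next we replace $G$ by its adjoint group. Thus $G\subset SL(V)$, where $V=\gfr$ has dimension $N$ and carries an inner product for which $\kfr$ acts by skew and $\pfr$ by symmetric operators. We identify $X$ with the closed set $\{gg^t:g\in G\}$ of positive definite operators, and $Y\in\pfr$ with the velocity of $\tau\mapsto e^{\tau Y}\cdot o$ at the base point $o$.

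\subsection{The representation}

Fix a maximal abelian subspace $\afr\subset\pfr$. Consider the finitely many non-zero subspaces $\bfr\subset\afr$ that are cut out by differences of weights of $\afr$ on $\Lambda^\bullet V$, including $\afr$ itself. These weights lie in the restricted root lattice. Hence each $\bfr$ contains an element $Y_\bfr\ne0$ with integer eigenvalues on $\Lambda^\bullet V$. Fix an integer $c$ larger than the absolute values of all these eigenvalues.

For $k\ge0$ put
\[
E=\bigotimes_{j=1}^N\Hom\bigl(\Lambda^j(V^{k+1}),\Lambda^jV\bigr)^{\otimes c^j},
\]
with the Hilbert--Schmidt inner product. The group $G$ acts on $E$ through the targets $\Lambda^jV$. Scaling the $i$-th summand of $V^{k+1}$ by $e^\tau$ gives a one-parameter group $e^{\tau D_i}$ on $E$, for $0\le i\le k$. The operators $D_i$ are symmetric, they commute with $G$ and with each other, and their sum is the scalar $d=\sum_j jc^j$. We write $D_m=\sum m_iD_i$ for $m\in\R^{k+1}$.

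A surjective linear map $W\colon V^{k+1}\to V$ determines a vector
\[
w(W)=\bigotimes_{j=1}^N(\Lambda^jW)^{\otimes c^j}\in E .
\]
Call $w\in E$ \emph{minimal} if $\langle Yw,w\rangle=0$ for all $Y\in\pfr$. Let $\Min$ be the set of minimal vectors in the closure of the set of all $w(W)/\|w(W)\|$. It is compact, semialgebraic and $K$-invariant. The exponents $c^j$ were chosen for the sake of the following lemma.

\begin{lemma}\label{LemStable}
If $w\in\Min$, $Y\in\pfr$ and $Yw=0$, then $Y=0$.
\end{lemma}

\begin{proof}
We can write $w=\bigotimes w_j^{\otimes c^j}$ with $w_j=\lim_n\Lambda^jW_n/\|\Lambda^jW_n\|$. Choose orthonormal eigenbases of $W_nW_n^t$, ordered by decreasing eigenvalues. Along a subsequence they converge to a basis $u_1,\dots,u_N$. Then $u_1\wedge\dots\wedge u_j$ is an eigenvector for the largest eigenvalue of $w_jw_j^t$, so it lies in the image of $w_j$.

Suppose $Y\ne0$. After applying an element of $K$ we may assume $Y\in\afr$. Since $e^{\tau Y}$ fixes the pure tensor $w$, it preserves each line $\R w_j$. Thus
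\[
\bfr=\{Y'\in\afr: Y'w_j\in\R w_j\text{ for all }j\}
\]
is one of the subspaces considered above. Write $Y_\bfr w_j=\lambda_jw_j$. Minimality gives $\sum c^j\lambda_j=0$. The $\lambda_j$ are integers with $|\lambda_j|<c$, so they all vanish. Hence $Y_\bfr$ annihilates every $u_1\wedge\dots\wedge u_j$. It is therefore strictly triangular as well as symmetric, which contradicts $Y_\bfr\ne0$.
\end{proof}

For $w\in\Min$ we may now define $Y_i(w)\in\pfr$ by requiring that $Y_i(w)w$ be the orthogonal projection of $D_iw$ onto $\pfr w$. By Lemma~\ref{LemStable} the maps $Y_i\colon\Min\to\pfr$ are continuous and semialgebraic. Since $w\perp\pfr w$, we have
\begin{equation}\label{EqSum}
Y_0+\dots+Y_k=0 .
\end{equation}

\subsection{Straight simplices}

For a positive definite operator $A$ on $V$ and $x\in X$ let
\[
F_A(x)=\prod_{j=1}^N\bigl(\tr\Lambda^j(x^{-1}A)\bigr)^{c^j}.
\]
If $A=WW^t$, then $F_A(gg^t)=\|g^{-1}w(W)\|^2$. The eigenvalues of $x^{-1}A$ are positive with product $\det A$. So every factor is bounded away from zero and the first is proper, whence $F_A$ is proper. Along the geodesic $\tau\mapsto ge^{\tau Y}\cdot o$ its second derivative at $0$ is $4\|Yw(g^{-1}W)\|^2$. If this vanishes, then $Yg^{-1}W\in\R\, g^{-1}W$, so $Y$ is scalar and hence zero.

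Thus $F_A$ has a unique critical point $\rho(A)\in X$, which is a non-degenerate minimum. The map $\rho$ is smooth, $G$-equivariant, invariant under scaling of $A$, and independent of $k$. For $x_0,\dots,x_k\in X$ we define
\[
\sigma=\sigma(x_0,\dots,x_k)\colon\Delta^k\to X,\qquad \sigma(t)=\rho\Bigl(\sum t_ix_i\Bigr).
\]
These smooth simplices are equivariant and compatible with faces.

Parametrize the interior of $\Delta^k$ by $s=(s_1,\dots,s_k)\in\R^k$, with $s_0=0$ and $t_i$ proportional to $e^{2s_i}$. Write $x_i=g_ig_i^t$, and let $w^0=w(W)$ for the block matrix $W=(g_0,\dots,g_k)$. Given $s$, choose $g\in G$ with $\sigma(s)=gg^t$. Then
\begin{equation}\label{EqHat}
w_s=g^{-1}e^{D_s}w^0\big/\|g^{-1}e^{D_s}w^0\|\in\Min .
\end{equation}

\begin{lemma}\label{LemDerivative}
We have $g^{-1}_*\,\partial\sigma/\partial s_i=Y_i(w_s)$ for $1\le i\le k$.
\end{lemma}

\begin{proof}
When $s_i$ is increased by $\tau$, the point $\sigma(s)$ moves to $ge^{Y(\tau)}\cdot o$ for a smooth curve $Y(\tau)\in\pfr$ with $Y(0)=0$. The vector $e^{-Y(\tau)}e^{\tau D_i}w_s$ is minimal. Differentiating this condition at $\tau=0$ gives $(D_i-Y'(0))w_s\perp\pfr w_s$.
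\end{proof}

\section{Integrals of thin forms}\label{SecIntegrals}

Fix $k\ge1$. For $w\in\Min$ let $\mu(w)$ be the norm of the linear functional
\[
\I^k\to\C,\qquad\varphi\mapsto\varphi\bigl(Y_1(w),\dots,Y_k(w)\bigr).
\]
The function $\mu$ is continuous and semialgebraic. We will show that $\mu(w_s)$ has uniformly bounded integral over $s\in\R^k$.

\subsection{The degenerate locus}

By Hilbert's theorem the algebra $\R[E]^G$ has finitely many non-constant generators $I_a$. We choose them to be eigenfunctions of the operators $e^{D_m}$; in particular they are homogeneous. The functions $\nu_a=|I_a|^{1/\deg I_a}$ are then $G$-invariant, homogeneous of degree one, and satisfy
\begin{equation}\label{EqWeights}
\nu_a(e^{D_m}w)=e^{\langle\chi_a,m\rangle}\nu_a(w)
\end{equation}
for vectors $\chi_a\in\R^{k+1}$ with coordinate sum $d$. Call a tuple $(a_0,\dots,a_k)$ \emph{free} if $\chi_{a_0},\dots,\chi_{a_k}$ are linearly independent, and put
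\[
h(w)=\max_{(a_0,\dots,a_k)\text{ free}}\ \min_{0\le l\le k}\nu_{a_l}(w),
\]
with $h=0$ if there is no free tuple.

We use the following form of the Kempf--Ness theorem \cite{KN}. Let $G_u$ be the compact group with Lie algebra $\kfr\oplus i\pfr$, acting unitarily on $E_\C$. If $v,v'\in E_\C$ are orthogonal to $\gfr_\C v$ and $\gfr_\C v'$ respectively, and all invariant polynomials agree on $v$ and $v'$, then $v'\in G_uv$. A minimal vector $w\in E$ is orthogonal to $\gfr_\C w$, because $\kfr$ acts by real skew operators.

\begin{lemma}\label{LemZero}
If $w\in\Min$ and $h(w)=0$, then $\mu(w)=0$.
\end{lemma}

\begin{proof}
The vectors $\chi_a$ with $I_a(w)\ne0$ do not span $\R^{k+1}$, so some $m\ne0$ is orthogonal to all of them. There is at least one such $\chi_a$, by the Kempf--Ness theorem applied to $w$ and $0$. Hence the coordinates of $m$ are not all equal. For real $\tau$ the vector $e^{i\tau D_m}w$ has the same invariants as $w$ and satisfies the same orthogonality condition. It therefore lies in $G_uw$. Differentiating and taking imaginary parts gives $D_mw=Hw$ for some $H\in\pfr$. Write $Y_i=Y_i(w)$. By Lemma~\ref{LemStable} and \eqref{EqSum},
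\begin{equation}\label{EqH}
H=\sum_{i=0}^km_iY_i=\sum_{i=1}^k(m_i-m_0)Y_i .
\end{equation}

We claim that $[H,Y_i]=0$. For $Z\in\kfr$ and a symmetric operator $T$ we have $2\langle Zw,Tw\rangle=\langle[T,Z]w,w\rangle$. This vanishes for $T\in\pfr$ and for $T=D_i$. So $Y_iw=\Pi D_iw$, where $\Pi$ is the orthogonal projection onto $\gfr w$. The symmetric operator $S=D_m-H$ annihilates $w$, and $SZw=-[H,Z]w$ for $Z\in\gfr$. Thus $S$ preserves $\gfr w$ and commutes with $\Pi$. It also commutes with $D_i$, so
\[
SY_iw=\Pi D_iSw=0,\qquad [H,[H,Y_i]]\,w=S^2Y_iw=0 .
\]
Lemma~\ref{LemStable} gives $[H,[H,Y_i]]=0$. The claim follows since $\operatorname{ad}H$ is symmetric.

Some coefficient on the right of \eqref{EqH} is non-zero, say the first. For thin $\varphi$ we conclude that $(m_1-m_0)\varphi(Y_1,\dots,Y_k)=\varphi(H,Y_2,\dots,Y_k)=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{ThmThin}}

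\begin{proposition}\label{PropEstimate}
There is a constant $C=C(X,k)$ such that every continuous thin $k$-form $\omega$ on $X$ satisfies
\[
\Bigl|\int_{\sigma(x_0,\dots,x_k)}\omega\Bigr|\le C\sup_X|\omega|\qquad\text{for all }x_0,\dots,x_k\in X .
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{LemDerivative} it suffices to bound $\int_{\R^k}\mu(w_s)\,ds$ independently of $w^0$. The functions $\mu$ and $h$ are continuous and semialgebraic on the compact set $\Min$, and $\mu$ vanishes wherever $h$ does. The \L ojasiewicz inequality \cite[Cor.~2.6.7]{BCR} gives $\mu\le C_1h^\delta$ on $\Min$ for some $C_1,\delta>0$.

It remains to bound the integral of $\min_l\nu_{a_l}(w_s)^\delta$ for each of the finitely many free tuples. This function is zero if some $\nu_{a_l}(w^0)$ vanishes. Otherwise \eqref{EqHat} and \eqref{EqWeights} give
\[
\lambda_l(s):=\log\frac{\nu_{a_l}(w_s)}{\nu_{a_0}(w_s)}=\langle\chi_{a_l}-\chi_{a_0},s\rangle+\log\frac{\nu_{a_l}(w^0)}{\nu_{a_0}(w^0)},\qquad 1\le l\le k .
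\]
If $C_2$ bounds all $\nu_a$ on the unit sphere, then
\[
\min_l\nu_{a_l}(w_s)\le C_2\exp\bigl(-\max_l|\lambda_l(s)|\bigr).
\]
The vectors $\chi_{a_l}-\chi_{a_0}$ form a basis of the hyperplane of coordinate sum zero. So $(\lambda_1,\dots,\lambda_k)$ is an affine automorphism of $\R^k$ whose linear part does not depend on $w^0$. The integral of $\exp(-\delta\max_l|\lambda_l|)$ is therefore finite and independent of $w^0$.
\end{proof}

Let $\omega$ be a closed thin form on $M$, lifted to $X$. By Stokes' theorem, integration over the simplices $\sigma(\gamma_0o,\dots,\gamma_ko)$ is a $\Gamma$-equivariant chain map from the de Rham resolution of $\R$ to the homogeneous bar resolution, and it extends the identity of $\R$. It thus sends $\omega$ to a cocycle representing $[\omega]$. This cocycle is bounded by Proposition~\ref{PropEstimate}, and Theorem~\ref{ThmThin} is proved.

\section{Thinness of harmonic forms}\label{SecHarmonic}

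\subsection{The Vogan--Zuckerman classification}

We regard a complex $k$-form on $M$ as an element of $(\Lambda^k\pfr_\C^*\otimes C^\infty(\Gamma\backslash G))^K$. By Kuga's lemma \cite[Ch.~II]{BW}, it is harmonic if and only if the Casimir operator annihilates its components. Consequently $K$-equivariant maps between submodules of $\Lambda^\bullet\pfr^*_\C$ take harmonic forms to harmonic forms.

For $\xi\in i\kfr$, split $\pfr_\C^*=U_+\oplus U_0\oplus U_-$ according to the signs of the eigenvalues of $\xi$. Note that $\dim U_+=\dim U_-$. Let $\eps_\xi$ span the top exterior power of $U_+$. Let $\V\subset\Lambda^\bullet\pfr_\C^*$ be the $K$-module generated by all forms
\begin{equation}\label{EqGenerators}
\eps_\xi\wedge\beta,\qquad\beta\in\Lambda^\bullet U_0\text{ invariant under the centralizer of $\xi$ in $\kfr$}.
\end{equation}

\begin{auxthm}[Vogan--Zuckerman {\cite[Thms.~3.3 and 4.1, Prop.~6.1]{VZ}}]\label{ThmVZ}
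Every harmonic form on $M$ takes its values in $\V$. For each $\xi$, the form $\eps_\xi$ generates an irreducible $K$-module. Exactly one irreducible unitary representation of $G$ contains this $K$-type and has Casimir eigenvalue zero, and it contains it once.
\end{auxthm}

If $P$ is a $K$-invariant form and $P_0$ is its component in $\Lambda^\bullet U_0$, then
\begin{equation}\label{EqRestrict}
\eps_\xi\wedge P=\eps_\xi\wedge P_0 .
\end{equation}
Indeed, a monomial of $\xi$-weight zero that is not in $\Lambda^\bullet U_0$ has a factor in $U_+$.

\subsection{Row forms}

For $SO_0(p,q)$, $SU(p,q)$ and $Sp(p,q)$ we identify $\left(\begin{smallmatrix}0&Z\\Z^*&0\end{smallmatrix}\right)\in\pfr$ with the real, complex or quaternionic $p\times q$ matrix $Z$. Let $e_i$ and $f_j$ be the standard bases of its target and source. We define \emph{row forms} by
\[
\zeta_u=\bigwedge_{j=1}^q u^tZf_j,\qquad
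\zeta_u=\bigwedge_{j=1}^q u^*Zf_j,\qquad
\zeta_u=\bigwedge_{j=1}^{2q}\{u,Zf_j\},
\]
respectively, each factor being a linear function of $Z$. In the first two cases $u\in\C^p$. In the third we view $Z$ as a map $\C^{2q}\to\C^{2p}$, take $u\in\C^{2p}$, and write $\{\cdot,\cdot\}$ for the invariant complex symplectic form.

\begin{lemma}\label{LemRows}
The ideal $\J$ contains the following forms:
\begin{enumerate}
\item[(i)] for $SO_0(p,q)$, every $\zeta_u\wedge\zeta_v$;
\item[(ii)] for $SU(p,q)$, every $\zeta_u\wedge\overline{\zeta_v}$ and every product of $q+1$ row forms;
\item[(iii)] for $Sp(p,q)$, every $\zeta_u$;
\item[(iv)] for $SO_0(n,2)$, every multiple of degree at least four of the K\"ahler form $\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $H\ne0$, and let $\ell\le q$ be the multiplicity of its largest singular value. After orthonormal changes of basis, which preserve the set of row forms up to scalars, $H$ is diagonal with this value in its first $\ell$ entries. An element of $\zfr(H)$ preserves the eigenspaces of $H$. It therefore has the shape
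\[
Z=\diag(S,Z'),\qquad S=S^*\text{ of size }\ell\times\ell .
\]
Let $u',v'$ be the components of $u,v$ in the first block. If $u'=0$, then the first factor of $\zeta_u$ vanishes on $\zfr(H)$. So assume $u',v'\ne0$.

The identities $u'^tSv'=v'^tSu'$, $u'^*Sv'=\overline{v'^*Su'}$ and $\{u',Su'\}=0$ are, in the three cases, non-trivial linear relations on $\zfr(H)$ among the factors of $\zeta_u\wedge\zeta_v$, $\zeta_u\wedge\overline{\zeta_v}$ and $\zeta_u$. In the unitary case the functions $u^*Zf_1=u'^*Sf_1$ span a space of dimension at most $q$, which gives the second part of (ii). For (iv), if $\ell=2$ then $\dim\zfr(H)\le3$. If $\ell=1$, then $\kappa$, which is a multiple of $\sum_iZ_{i1}\wedge Z_{i2}$, vanishes on $\zfr(H)$.
\end{proof}

The lemma applies, with no restriction on the degree, to the special cycles studied by Kudla and Millson \cite{KM}.

\begin{corollary}
Let $\Sigma$ be a closed oriented totally geodesic submanifold immersed in $M$, modelled on $SO_0(p-j,q)\subset SO_0(p,q)$ with $j\ge2$, or on $SU(p-j,q)\subset SU(p,q)$ or $Sp(p-j,q)\subset Sp(p,q)$ with $j\ge1$. Then the Poincar\'e dual of $\Sigma$ is bounded.
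\end{corollary}

\begin{proof}
The conormal volume form $\nu$ of $\Sigma$ lies in $\J$ by Lemma~\ref{LemRows}. Let $\omega$ be the harmonic form dual to $\Sigma$, and let $\psi$ be its component orthogonal to $\J$. Then $\psi$ is harmonic, and $\|\psi\|^2=\int_M\omega\wedge*\psi=\pm\int_\Sigma\langle\nu,\psi\rangle=0$. So $\omega$ is thin, and Theorem~\ref{ThmThin} applies.
\end{proof}

\subsection{Proof of Proposition~\ref{PropSplit}}\label{SubsecSplit}

Let $G=SO_0(p,q)$, so that $\pfr_\C^*=\C^p\otimes\C^q$. The description of $\V$ in low degrees that we now recall is well known; compare \cite{BMM}.

The curvature of the tautological bundle is, up to sign, the matrix $\Omega_{jl}=\sum_iZ_{ij}\wedge Z_{il}$. For any $m,q\ge1$ the resulting Chern--Weil map
\begin{equation}\label{EqCW}
H^b(BSO(q);\C)\longrightarrow\bigl(\Lambda^b(\C^m\otimes\C^q)\bigr)^{SO(m)\times SO(q)}\quad\text{is bijective for }b<m .
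\end{equation}
Indeed, up to scalars it is the map to the cohomology of the Grassmannian of oriented $q$-planes in $\R^{m+q}$, and the corresponding Stiefel manifold is $(m-1)$-connected. The ring $H^\bullet(BSO(q);\R)$ is $\Pol$ for odd $q$, and $\Pol[\mathsf e]$ for even $q$, where $\mathsf e$ is the Euler class. Note that the hypotheses of Theorem~\ref{ThmOrth} give
\begin{equation}\label{EqRange}
k-q\le p-4\qquad\text{whenever }k\ge q .
\end{equation}

We embed symmetric $q$-tensors $\phi$ on $\R^p$ into $\Lambda^q\pfr^*_\C$ by
\begin{equation}\label{EqEmbed}
\widehat\phi\,(w_1v_1^t,\dots,w_qv_q^t)=\det(v_1,\dots,v_q)\,\phi(w_1,\dots,w_q).
\end{equation}
This map is $K$-equivariant and sends $u^{\otimes q}$ to $\zeta_u$. Let $\E$ be the image of the trace-free tensors. For $p\ge3$ it is irreducible and self-dual, and it is generated by $\zeta_u$ for any isotropic $u\ne0$.

Consider a generator \eqref{EqGenerators} of degree $k$. Suppose that $\xi$ acts non-trivially on $\C^q$. Its spectrum there is symmetric about zero. So each eigenspace has codimension at least two if $q\ge3$, and codimension one if $q=2$. Hence $\dim U_+\ge p$, respectively $\dim U_+\ge p/2$, which exceeds $k$. Thus $\xi$ acts trivially on $\C^q$, and $\eps_\xi=\zeta_{u_1}\wedge\dots\wedge\zeta_{u_j}$, where the $u_i$ are isotropic eigenvectors for the positive eigenvalues of $\xi$ on $\C^p$.

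If $j=0$ the generator is invariant, and if $j\ge2$ it lies in $\J$. In both cases it is thin, by Lemmas~\ref{LemInvariant} and~\ref{LemRows}. If $j=1$, then $U_0=\C^{p-2}\otimes\C^q$. By \eqref{EqRestrict}, \eqref{EqCW} and \eqref{EqRange} the generator equals $\zeta_{u_1}\wedge P$ with $P\in H^{k-q}(BSO(q);\C)$. For even $q$, Wick's formula shows that the Pfaffian of $\Omega$ is the mean of $\zeta_v$ over standard Gaussian $v\in\R^p$. So $\zeta_{u_1}\wedge\mathsf e\in\J$ by Lemma~\ref{LemRows}. We have shown that
\[
\V^k\subset\I^k+\E\wedge\Pol^{k-q}.
\]
If $k\ge q$, the same list shows that $\V^q$ is the sum of $\E$ and the invariant forms. A harmonic form with values in the invariant forms has constant coefficients. Hence $H^q_\perp(M)\otimes\C$ is the space of harmonic forms with values in $\E$.

Now choose a $K$-equivariant right inverse of the map $\I^k\oplus(\E\otimes\Pol^{k-q})\to\I^k+\E\wedge\Pol^{k-q}$. Applying it to a harmonic form and taking real parts proves Proposition~\ref{PropSplit}.

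\subsection{Proof of Theorem~\ref{ThmOther}}

By Theorems~\ref{ThmThin} and~\ref{ThmVZ} it suffices to show that the generators \eqref{EqGenerators} of the stated degrees and types are thin. If $U_+=0$, this is Lemma~\ref{LemInvariant}, so assume $U_+\ne0$. In the Hermitian cases $\beta$ is invariant under the center of $\kfr$ and thus has type $(m,m)$ for some $m$.

(i) Here $\pfr_\C^*=\C^{2p}\otimes\C^{2q}$. If $\xi$ acts non-trivially on $\C^{2q}$, its eigenspaces there have codimension at least two, so $\dim U_+\ge2p$. Otherwise $\eps_\xi$ is a product of row forms and lies in $\J$.

(ii) Let $x_i$ and $y_j$ be the eigenvalues of $\xi$ on $\C^p$ and $\C^q$. Then $\dim U_+$ is the number of pairs with $x_i\ne y_j$. As it is less than $p$, all $y_j$ are equal. So $\eps_\xi$ is a product of $a$ row forms and $b$ conjugate row forms, and $|s-t|=|a-b|q$. By hypothesis either $a,b\ge1$ or $\max(a,b)>q$. In both cases $\eps_\xi\in\J$ by Lemma~\ref{LemRows}.

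(iii) The Hodge decomposition of $\pfr^*_\C$ is $(\C^n\otimes f_+)\oplus(\C^n\otimes f_-)$ for isotropic $f_\pm\in\C^2$, labelled so that $\xi f_\pm=\pm yf_\pm$ with $y\ge0$. Let $j$ be the number of eigenvalues of $\xi$ on $\C^n$ that exceed $y$. Then $\eps_\xi$ is divisible by $j$ row forms, and one of its two Hodge degrees is $j$. If $j\ge2$ we are done. Otherwise $m\ge1$, since $s,t\ge2$.

If $y>0$, then $U_0=(W\otimes f_-)\oplus(W^*\otimes f_+)$, where $W$ is the $y$-eigenspace in $\C^n$. Being invariant under $\mathfrak{gl}(W)$, the form $\beta$ is proportional to $\kappa_0^m$. If $y=0$, then $j=1$, and $\beta$ is an invariant form on the complex quadric of dimension $n-2$. As $2m\ne n-2$ by hypothesis, it is again proportional to $\kappa_0^m$. By \eqref{EqRestrict} the generator is divisible by $\kappa$, and Lemma~\ref{LemRows}(iv) completes the proof.

\section{Unbounded classes}\label{SecUnbounded}

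It remains to prove Proposition~\ref{PropUnbounded}. We may assume $k\ge q$, so that $p\ge4$ by \eqref{EqRange}. The usual way to show that a class is unbounded is to pair it with a cycle that has a circle factor. We have no such cycles at hand for an arbitrary lattice. Instead we move the class into a fixed unitary representation and restrict it to a subgroup with a central factor $\R$.

\subsection{Reformulation of the statement}

We use three standard facts.
\begin{itemize}
\item[(F1)] For a unitary representation $\U$ of $G$, the continuous cohomology $H_c^\bullet(G;\U)$ is computed by the complex $(\Lambda^\bullet\pfr^*_\C\otimes\U^\infty)^K$, whose Laplacian is minus the Casimir operator. The corresponding isomorphism holds for connected reductive subgroups, and it is natural in the group and in $\U$ \cite[Chs.~II and IX]{BW}, \cite{Blanc}.
\item[(F2)] If a closed form on $M$ has bounded class, then the class that it defines in $H^\bullet_c(G;L^2(\Gamma\backslash G))$ comes from continuous bounded cohomology. This follows from bounded induction \cite[\S10.1]{Monod01}.
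\item[(F3)] If a Lie group $L$ has a closed amenable normal subgroup with no non-zero invariant vector in $\U$, then $H^\bullet_{cb}(L;\U)=0$ \cite[Cor.~7.5.10]{Monod01}.
\end{itemize}

Write points of $\R^{p+q}$ as $x=(x_+,x_-)$, put $Q=|x_+|^2-|x_-|^2$, and let $\U=L^2(\R^{p+q})$. Fix a smooth function $\chi\ge0$ with compact support in $(0,\infty)$ which is positive on $[1,4]$. In the notation of \eqref{EqEmbed} let
\[
\Phi=\widehat\phi,\qquad\phi(x)=\chi(Q(x))\,\nabla^q|x_+|^{2-p},
\]
where the derivatives are taken in $x_+$. These are the classical functions in the discrete series of the hyperboloid \cite{Strichartz}. We check what we need directly.

\begin{lemma}\label{LemModel}
We have $\Phi\in(\E\otimes\U^\infty)^K$, and the Casimir operator annihilates the components of $\Phi$. This holds for all $p\ge3$ and $q\ge1$.
\end{lemma}

\begin{proof}
Put $n=p+q$. Equivariance is clear, and $\phi$ is trace-free because $|x_+|^{2-p}$ is harmonic. A component $\psi$ of $\nabla^q|x_+|^{2-p}$ is smooth on $\{x_+\ne0\}$ and homogeneous of degree $2-n$. The same holds for its derivatives along $\gfr$, which are therefore $O(|x|^{2-n})$ on the cone $\{Q\ge0\}$. The factor $\chi(Q)$ is $G$-invariant. Its support avoids the origin and meets the ball of radius $R$ in volume $O(R^{n-2})$. So all these derivatives, multiplied by $\chi(Q)$, are square integrable. Finally, the Casimir operator is a multiple of $Q\,\square-\vartheta(\vartheta+n-2)$, where $\square$ is the Laplacian of $Q$ and $\vartheta$ is the Euler field. This annihilates $\psi$.
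\end{proof}

Suppose now that Proposition~\ref{PropUnbounded} fails. Choose an irreducible summand $\pi$ of $L^2(\Gamma\backslash G)$ in which some $\alpha_i$ has non-zero projection. By Theorem~\ref{ThmVZ}, $\pi$ is the unique irreducible unitary representation with Casimir eigenvalue zero that contains $\E$, and $(\E\otimes\pi)^K$ is spanned by one element $\alpha$. The projection of $\sum\alpha_i\wedge P_i$ is thus $\alpha\wedge P$ with $0\ne P\in\Pol^{k-q}\otimes\C$.

Decompose the subrepresentation of $\U$ generated by the components of $\Phi$ as a direct integral. By Lemma~\ref{LemModel}, almost every constituent has Casimir eigenvalue zero and contains $\E$. This subrepresentation is therefore a multiple of $\pi$, and some bounded intertwiner $\pi\to\U$ takes $\alpha$ to $\Phi$. By (F2), the class of $\Phi\wedge P$ in $H^k_c(G;\U)$ comes from $H^k_{cb}(G;\U)$.

Let $H=e_1f_1^t\in\pfr$. Let $G'=SO_0(p-1,q-1)$ act on the orthogonal complement of $e_1$ and $f_1$, and mark objects belonging to $G'$ with a prime. Put $L=\exp(\R H)\times G'$. No non-zero vector of $\U$ is fixed by $\exp(\R H)$. By (F1) and (F3), the restriction of $\Phi\wedge P$ to $\R H\oplus\pfr'$ is exact. Contract this relation with $H$ and restrict it to $\pfr'$. Since $\iota_HP$ vanishes on $\pfr'\subset\zfr(H)$ by Lemma~\ref{LemInvariant}, we obtain
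\begin{equation}\label{EqCoboundary}
\eta\wedge P'=H\beta_0-d'\beta_1,\qquad\eta=(\iota_H\Phi)|_{\pfr'},\quad P'=P|_{\pfr'} .
\end{equation}
Here $\beta_0$ and $\beta_1$ are $K'$-equivariant forms on $\pfr'$ with values in the $L$-smooth vectors of $\U$. We will show that \eqref{EqCoboundary} is impossible.

\subsection{Proof of Proposition~\ref{PropUnbounded}}

Write $x_+=(x_1,y)$ with $y\in\R^{p-1}$, and put $m=q-1$. By \eqref{EqEmbed}, $\eta$ is the form attached to the symmetric tensor $\chi(Q)\nabla_y^m\partial_1|x_+|^{2-p}$ on $\R^{p-1}$. Let $\Phi'$ be the analogue of $\Phi$ for $G'$. It is attached to the trace-free tensor $\chi(Q')\nabla_y^m|y|^{3-p}$.

\begin{lemma}\label{LemSign}
At every point of $\R^{p+q}$ with $x_1>0$, the inner product of $\eta\wedge P'$ and $\Phi'\wedge P'$ is real and non-positive. It is negative where $\chi(Q)\chi(Q')\ne0$.
\end{lemma}

\begin{proof}
The ring $\Pol$ injects into $H^\bullet(BSO(q-1);\R)$, and $P'$ is the characteristic form of the image of $P$. By \eqref{EqCW} and \eqref{EqRange}, $P'$ is non-zero on a block of size $(p-3)\times(q-1)$. So \eqref{EqRestrict} gives $\zeta'_u\wedge P'\ne0$ for isotropic $u\ne0$. The trace-free tensors form an irreducible $SO(p-1)$-module that occurs once in $S^m\C^{p-1}$. By Schur's lemma, the inner product in question is therefore a fixed positive multiple of the inner product of the two tensors.

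For a function $F$ of one variable,
\[
\nabla^m_yF(|y|^2)=2^mF^{(m)}(|y|^2)\,y^{\otimes m}+\text{terms orthogonal to the trace-free tensors}.
\]
Apply this to $F_1(z)=(2-p)\,x_1(x_1^2+z)^{-p/2}$ and $F_2(z)=z^{(3-p)/2}$. If $(y^{\otimes m})_0$ denotes the trace-free part, the inner product of the two tensors equals
\[
4^m\,\chi(Q)\chi(Q')\,F_1^{(m)}(|y|^2)\,F_2^{(m)}(|y|^2)\,\bigl|(y^{\otimes m})_0\bigr|^2 .
\]
For $x_1>0$ and $p\ge4$ the two derivatives have signs $(-1)^{m+1}$ and $(-1)^m$. Moreover $y\ne0$ wherever $\chi(Q')\ne0$.
\end{proof}

In the plane spanned by $e_1$ and $f_1$, parametrize the sector around $e_1$ by $\sqrt\varrho\,(\cosh\tau,\sinh\tau)$ with $\varrho>0$. The area form is $\frac12d\varrho\,d\tau$, the element $H$ acts as $\pm\partial_\tau$, and $Q=\varrho+Q'$. Choose a smooth compactly supported function $\theta\ge0$ on $\R$ that equals $1$ on $[-1,1]$. For $R\ge1$ define
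\[
\Psi_R=\chi(\varrho)\,\theta(\tau/R)\,\Phi'\wedge P',
\]
extended by zero outside the sector.

By Lemma~\ref{LemModel} for $G'$, the components of $\Psi_R$ are $L$-smooth vectors of $\U$ that are annihilated by the Casimir operator of $G'$. So $\Psi_R$ is harmonic for $d'$ by (F1), and hence orthogonal to $d'\beta_1$. Since $H$ is skew-adjoint, \eqref{EqCoboundary} gives
\[
|\langle\eta\wedge P',\Psi_R\rangle|\le\|\beta_0\|\,\|H\Psi_R\|=O(R^{-1/2}).
\]
On the other hand, by Lemma~\ref{LemSign} the integrand of $\langle\eta\wedge P',\Psi_R\rangle$ is everywhere non-positive. On the set where $\varrho,Q'\in[1,2]$ and $|\tau|\le1$, it is negative and independent of $R$. The left-hand side is therefore bounded below by a positive constant. This contradiction proves Proposition~\ref{PropUnbounded}, and with it Theorem~\ref{ThmOrth}.

\end{document}
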